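\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\alp}{\alpha}
\newcommand{\ab}{{\alpha,\beta}}
\newcommand{\tr}{\mathrm{tr}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Error bounds for degenerate Isaacs equations]{Algebraic error bounds for monotone schemes for degenerate Isaacs equations, with the optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
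We prove that monotone, stable schemes with a power-type consistency error converge at an algebraic rate for every second order Isaacs equation in $\R^N$ with bounded Lipschitz coefficients and a positive discount. The equation may be degenerate, and no convexity is assumed. Our exponent is of order $1/\log N$. We show that this order is optimal, already for the standard finite difference scheme with constant diagonal diffusion matrices. In particular, the dimension-free rates known for Bellman equations do not extend to Isaacs equations. The main tool is a quantitative version of Ishii's lemma.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the rate of convergence of approximation schemes for the Isaacs equation
\begin{equation}\label{E}
F(x,u,Du,D^2u)=0\quad\text{in}\quad\R^N,
\end{equation}
where
\begin{equation}\label{defF}
F(x,r,p,X)=\inf_{\alp\in\A}\sup_{\beta\in\B}\big\{-\tr[a^\ab(x)X]+b^\ab(x)\cdot p+f^\ab(x,r)\big\}.
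\end{equation}
The index sets are arbitrary, the data are Lipschitz continuous, and $f$ is strictly increasing in $r$; see Section \ref{Sec:Main}. The matrices $a^\ab$ are only positive semidefinite. Solutions are understood in the viscosity sense \cite{CIL}. Following Barles and Souganidis \cite{BS}, who proved that monotone, stable and consistent schemes converge, we write a scheme as
\begin{equation}\label{S}
S(h,x,u_h(x),[u_h]_x)=0\quad\text{in}\quad\R^N.
\end{equation}
Here $h$ is the discretization parameter and $[u_h]_x$ stands for the values of $u_h$ that the scheme uses at $x$.

For first order equations, error bounds go back to Crandall and Lions \cite{CL} and need no convexity. For second order equations they were first proved by Krylov \cite{K1,K2}, and developed by Barles and Jakobsen \cite{BJ1,BJ2}. These results allow degeneracy and give exponents independent of $N$, but they require $F$ to be convex or concave.

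Without convexity, three cases have been treated. The first is $N=1$ \cite{J1}. The second is the obstacle problem $\min\{F,u-g\}=0$ with a Bellman operator $F$. For this problem Jakobsen \cite{J2} obtained, under additional hypotheses on the scheme, one third of the exponent of the convex case, and one half if $g$ is semiconvex. Bonnans, Maroso and Zidani \cite{BMZ} treated it by Krylov's regularization and switching systems. The third case is that of uniformly elliptic equations in bounded domains, where Caffarelli and Souganidis \cite{CS} proved an algebraic rate; see also \cite{Tu,K3,SZ}. The exponent is not explicit there, and may depend on the ellipticity constants. There are also bounds for degenerate nonlocal Isaacs equations of order less than two \cite{BCJ}, whose exponents vanish as the order tends to two. To our knowledge no error bound was known for \eqref{E} in general; see the discussion in \cite{BCJ}.

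We prove such a bound, and we determine how its exponent depends on $N$. Both results can be seen on the model problem
\begin{equation}\label{model}
u+\inf_{\alp\in\A}\max_{0\le j\le N}\big\{-\del_j^2u+f^{\alp,j}(x)\big\}=0\quad\text{in}\quad\R^N,
\end{equation}
where $\del_0^2u:=0$ and the $f^{\alp,j}$ are uniformly bounded and uniformly Lipschitz. The standard scheme replaces $\del_j^2u$, $j\geq1$, by
\begin{equation}\label{modelS}
\Delta_{e_j}u_h(x)=\frac{u_h(x+he_j)-2u_h(x)+u_h(x-he_j)}{h^2}.
\end{equation}
Let $\gamma_N$ be the supremum of those $\theta$ for which $\|u-u_h\|_{L^\infty}=O(h^\theta)$ holds for every equation \eqref{model}. Proposition \ref{FDMrate} and Theorem \ref{lower} give absolute constants $c,C>0$ such that
$$\frac{c}{\log N}\le\gamma_N\le\frac{C}{\log N}\qquad\text{for }N\ge7.$$
For Bellman equations the exponent of this scheme is at least $1/2$ in every dimension. The lower bound on $\gamma_N$ is a special case of our main result, Theorem \ref{main}, which covers all equations \eqref{E}, including those with $x$-dependent diffusion. It needs no convexity of the scheme and no regularity estimate for $u_h$.

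Here is how the proofs go. Ishii's lemma yields test functions that touch on neighbourhoods of unknown size, and these cannot be inserted into a scheme. We show that, up to an error $\kappa$ in the Hessians, the touching can be arranged on balls of radius $\kappa^{O(\log N)}$. The key step finds two points near which the two functions are separated by a function that is quadratic in \emph{half} of the variables. This costs a power of $\kappa$ that does not depend on $N$. Optimizing over those variables leaves the same problem in half the dimension, so about $\log_2N$ steps suffice.

The counterexample rests on the fact that a scheme misreads data oscillating on the scale of the grid. Lipschitz data can do so only with a tiny amplitude. But a non-convex equation can read off the position from the Hessian of its solution. We show that multiplying the dimension by seven improves the resolution of this reading by a large factor $R$. The loss in amplitude is a power of $R$, and it does not accumulate when the step is repeated.

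Test functions that touch on balls of a definite size were used in \cite{CS}. Our counting argument is a relative of Jensen's lemma \cite[Lemma A.3]{CIL}, and the use of shifts as additional parameters in it was suggested by Savin's measure estimate in higher codimension \cite{Sa}. The auxiliary operators of Section \ref{Sec:Ishii} are in the spirit of the games of Kohn and Serfaty \cite{KS}.

We use the following notation. The sup norm is $|f|_0$, the H\"older seminorm of order $\mu\in(0,1]$ is $[f]_\mu$, and $|f|_\mu=|f|_0+[f]_\mu$ is the norm of $C^{0,\mu}(\R^N)$. By $|D^k\phi|_0$ we mean the largest sup norm of a partial derivative of order $k$. For a symmetric matrix, $|X|$ is the operator norm. The closed ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. A function $u$ is $L$-semiconvex if $u+\frac L2|x|^2$ is convex, and $L$-semiconcave if $-u$ is $L$-semiconvex. Finally,
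$$n_N=\lceil\log_2(N+1)\rceil .$$

Section \ref{Sec:Ishii} contains the quantitative form of Ishii's lemma, and Section \ref{Sec:Main} the error bound. Section \ref{Sec:App} treats concrete schemes. Optimality is proved in Section \ref{Sec:Low}, with the main construction placed in the Appendix.

\section{A quantitative version of Ishii's lemma}\label{Sec:Ishii}

If a semiconvex function touches a semiconcave one from below, then the theorems of Jensen and Aleksandrov give nearby points where the Hessians are almost ordered. The next theorem adds a lower bound for the radius on which the corresponding paraboloids touch. No equation is involved.

\begin{theorem}\label{QI}
For every $N\geq0$ there are $\kappa_N,C_N>0$ with the following property. Let $0<\kappa\le\kappa_N$, and let $u,v$ be continuous on $B_1\subset\R^N$, with $u$ $1$-semiconvex, $v$ $1$-semiconcave, and
$$u\le v+\kappa\quad\text{in }B_1,\qquad u(0)\ge v(0).$$
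Then there are points $x,y\in B_{1/2}$ at which $v-u\le5\kappa$, vectors $p,q$ with $|p-q|\le C_N$, and a symmetric matrix $X$ with $|X|\le2$, such that for $|z|\le\kappa^{71n_N}$,
\begin{equation}\label{touch}
\begin{aligned}
u(x+z)&\le u(x)+p\cdot z+\tfrac12Xz\cdot z+C_N\kappa|z|^2,\\
v(y+z)&\ge v(y)+q\cdot z+\tfrac12Xz\cdot z-C_N\kappa|z|^2.
\end{aligned}
\end{equation}
\end{theorem}

\subsection*{The proof of Theorem \ref{QI}}

Most of the work lies in the following lemma, which removes half of the variables.

\begin{lemma}\label{half}
Let $N,L\ge1$, let $\kappa>0$ be small in terms of $N$ and $L$, and put $\rho=\kappa^{70}$. Let $u$ be $L$-semiconvex and $v$ be $L$-semiconcave in $\R^N$, with $|u|_1,|v|_1\le L$. Assume that $u\le v$, with equality at some point, and let $\Omega=\{v-u<4\kappa\}$. Then there are $x,y\in\Omega$, $p\in\R^N$, a polynomial $Q$ of degree at most two, and an orthogonal projection $\pi$ of rank at most $N/2$ such that
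\begin{equation}\label{sep}
u(x+z)-u(x)-p\cdot z-Q(z)\le v(y+z')-v(y)-Q(z')+2\kappa\rho^2
\end{equation}
for all $z,z'\in B_\rho$ with $\pi z=\pi z'$.
\end{lemma}

\begin{proof}
We may assume that $u(0)=v(0)$. Suppose that the conclusion is false. The constants $c,C>0$ below depend only on $N$ and $L$. Put
$$\ell=\kappa^{42},\quad\delta=\kappa^{62},\quad s=1/\lfloor\kappa^{-60}\rfloor,\quad\eps=s\kappa^2,\quad\tau=s\ell^2/\kappa,$$
so that $\delta\le\eps$, $\tau\le2\kappa^{143}$ and $\kappa\rho^2=\kappa^{141}$. Let $\Gamma_j$ be the centred Gaussian density with covariance $j\ell^2I$. Then
\begin{equation}\label{gauss}
\Gamma_1(z-z_0)+\ell|D\Gamma_1(z-z_0)|\le C\,\Gamma_2(z)\qquad\text{for }z\in\R^N,\ |z_0|\le\ell.
\end{equation}

1) \emph{Two monotone operators.} Call $\theta:B_\rho\to\R$ \emph{flat} if there are $Q$ and $\pi$ as in the lemma such that
$$|(\theta-Q)(z)-(\theta-Q)(z')|\le\kappa\rho^2\quad\text{whenever}\quad\pi z=\pi z'.$$
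Adding an affine function preserves flatness. For bounded $\phi$, let $T_1\phi(x)$ be the supremum of $\phi(x)-\kappa\rho^2$ and of all numbers $k$ such that
$$k+u(x'+z)-u(x')-p\cdot z\le\phi(x+z)\quad\text{for }z\in B_\rho,$$
for some $x'\in\Omega$ and $p\in\R^N$. Define $T_0\phi(x)$ in the same way, but require in addition that a flat function lies between the two sides. For $t\in[0,1]$ let $T_t=(1-t)T_0+tT_1$. Then
\begin{equation}\label{order}
\phi-\kappa\rho^2\le T_0\phi\le T_t\phi\le T_1\phi\le\phi.
\end{equation}
The definitions also give:
\begin{itemize}
\item[(T)] If $\psi(x'+z)-m-p\cdot z\le\phi(x+z)$ on $B_\rho$, then $T_t\psi(x')\le T_t\phi(x)+m$. If a flat function lies between the two sides, then even $T_1\psi(x')\le T_0\phi(x)+m$.
\end{itemize}
In particular $T_t$ is monotone, commutes with the addition of constants, and does not increase Lipschitz constants. Clearly $T_1u=u$ in $\Omega$. Moreover $T_0v=v-\kappa\rho^2$ in $\Omega$, since an admissible $k>v(y)-\kappa\rho^2$ in the definition of $T_0v(y)$, $y\in\Omega$, would give \eqref{sep}.

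2) \emph{A chain of functions.} Let $f=\frac12(u+v)$, $\nu=\kappa^2\rho^2/\ell^2$, and
$$\Phi_t\phi=(1-\rho^2-\nu)T_t\phi+\nu\,\Gamma_2*\phi+\rho^2f.$$
This map is monotone, and $\Phi_t(\phi+m)=\Phi_t\phi+(1-\rho^2)m$ for constants $m$. It is therefore a contraction of the set of bounded $L$-Lipschitz functions. Let $\phi_t$ be its fixed point. By iteration, $\Phi_tw\ge w+\rho^2m$ implies $\phi_t\ge w+m$, and likewise with both inequalities reversed. With \eqref{order} this gives
$$|\phi_t|_0\le L+1,\qquad|\phi_{t+s}-\phi_t|_0\le s\kappa.$$
We have $\Gamma_2*u\ge u-C\ell^2$ and $\Gamma_2*v\le v+C\ell^2$, and $f-u=v-f\ge2\kappa$ outside $\Omega$. Using step 1 in $\Omega$ and \eqref{order} outside $\Omega$, we get
$$\Phi_1u\ge u-C\kappa^2\rho^2,\qquad\Phi_0v\le v-\tfrac12\kappa\rho^2+C\kappa^2\rho^2\qquad\text{in }\R^N.$$
Hence $\phi_1(0)-\phi_0(0)\ge\kappa/3$. So for some $t$ the functions $\psi=\phi_{t+s}$ and $\phi=\phi_t$ satisfy
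$$\psi(0)-\phi(0)\ge s\kappa/3.$$
We fix these two functions.

The fixed point equation and \eqref{order} show that $r=\psi-\Gamma_2*\psi$ satisfies $|r|_0\le C\rho^2/\nu=C\ell^2\kappa^{-2}$. The function $\bar\psi=\Gamma_1*\psi$ equals $\sum_{j=0}^{k-1}\Gamma_{2j+1}*r+\Gamma_{2k+1}*\psi$ for every $k$, and $\|D^3\Gamma_j\|_{L^1}\le Cj^{-3/2}\ell^{-3}$. Letting $k\to\infty$ we find
\begin{equation}\label{third}
|D^3\bar\psi|_0\le C\kappa^{-2}\ell^{-1}=C\kappa^{-44}.
\end{equation}

3) \emph{Maximum points.} For $\xi=(a,d)\in\mathcal P:=B_\eps\times B_\delta$ let
$$g_\xi(y)=\psi(y+d)-\phi(y)-\eps|y|^2+a\cdot y,\qquad H(\xi)=\max g_\xi.$$
Let $y$ be any maximum point of $g_\xi$, and put $m=\psi(y+d)-\phi(y)$. Since $H(\xi)\ge g_\xi(0)\ge s\kappa/3-L\delta$ and $m\le s\kappa+L\delta$, we have
$$|y|\le2\kappa^{-1/2},\qquad m\ge s\kappa/4.$$
With $p_*=2\eps y-a$ and $\omega(z)=H(\xi)-g_\xi(y+z)\ge0$,
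$$\psi(y+d+z)=\phi(y+z)+m+p_*\cdot z+\eps|z|^2-\omega(z).$$
In particular
\begin{equation}\label{star}
\psi_*(z):=\psi(y+d+z)-m-\eps\rho^2-p_*\cdot z\le\phi(y+z)\quad\text{for }z\in B_\rho.
\end{equation}
By (T) and \eqref{order}, $T_{t+s}\psi(y+d)\le T_t\phi(y)+m+\eps\rho^2+s\kappa\rho^2$. We subtract the fixed point equations for $\psi$ at $y+d$ and for $\phi$ at $y$. Since $\nu\ell^2\le\rho^2$ and $|f(y+d)-f(y)|\le L\eps$, the result is
\begin{equation}\label{key}
\rho^2m+\nu\int\omega\,\Gamma_2\,dz\le s\kappa\rho^2+C\eps\rho^2.
\end{equation}
This has two consequences. First,
\begin{equation}\label{tight}
\int\big(H(\xi)-g_\xi(y+z)\big)\Gamma_2(z)\,dz\le2\tau.
\end{equation}
Second, \emph{no flat function lies between the two sides of \eqref{star}}. Otherwise (T) would give \eqref{key} without the term $s\kappa\rho^2$, and so $m\le Cs\kappa^2$, which is false. In the remaining steps we find a $\xi$ for which such a flat function does exist.

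4) \emph{Approximate convexity.} Let $\tilde H(a,d)=H(a,d)+\frac12a\cdot d$. If $\xi_\pm=\xi\pm(a',e)$ lie in $\mathcal P$, then $|e|\le\ell$, and regrouping the terms gives
$$g_{\xi_+}(x)+g_{\xi_-}(x+e)=g_\xi(x)+g_\xi(x+e)-a'\cdot e\qquad\text{for all }x.$$
Integrate this against $\Gamma_1(x-y)$, where $y$ is a maximum point of $g_\xi$. By \eqref{gauss} and \eqref{tight} we get $H(\xi_+)+H(\xi_-)\ge2H(\xi)-a'\cdot e-C\tau$, that is,
$$\tilde H(\xi_+)+\tilde H(\xi_-)\ge2\tilde H(\xi)-C\tau.$$
On a segment in $\mathcal P$, let $M$ be the maximum of the continuous function $\tilde H$ minus its chord. Take for $\xi$ a point where $M$ is attained, and for $\xi_-$ the nearer endpoint. Then $M\ge2M-C\tau$, so $M\le C\tau$. Repeating this $N$ times gives
\begin{equation}\label{cvx}
\tilde H\Big(\sum_{i=0}^N\lambda_i\xi_i\Big)\le\sum_{i=0}^N\lambda_i\tilde H(\xi_i)+C\tau
\end{equation}
for all convex combinations of $N+1$ points of $\mathcal P$.

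5) \emph{Counting.} Cover $B_{2\kappa^{-1/2}}$ by $C(\kappa^{1/2}\ell)^{-N}$ balls of radius $\ell$. For one of them, say $B_\ell(y_0)$, the compact set $\mathcal S$ of those $\xi\in\mathcal P$ for which $g_\xi$ has a maximum point in this ball satisfies
$$|\mathcal S|\ge c(\eps\delta\kappa^{1/2}\ell)^N.$$
Let $G_\xi=\Gamma_1*g_\xi$. Then $G_\xi(y_0)\le H(\xi)$ for all $\xi$. For $\xi\in\mathcal S$, \eqref{gauss} and \eqref{tight} give
\begin{equation}\label{G}
H(\xi)\le G_\xi(y_0)+C\tau,\qquad|DG_\xi(y_0)|\le C\tau/\ell.
\end{equation}
Up to terms independent of $\xi$, we have $G_\xi(y_0)=\bar\psi(y_0+d)+a\cdot y_0$ and $DG_\xi(y_0)=D\bar\psi(y_0+d)+a$. So for fixed $d$, the $a$ with $(a,d)\in\mathcal S$ lie in a ball of radius $C\tau/\ell$. By Fubini's theorem, the projection $E\subset B_\delta$ of $\mathcal S$ to the $d$-space satisfies
$$|E|\ge c(\eps\delta\kappa^{1/2}\ell^2/\tau)^N=c(\kappa^{7/2}\delta)^N.$$

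Choose a simplex of maximal volume with vertices $d_0,\dots,d_N\in E$. The barycentric coordinates of all points of $E$ lie in $[-1,1]$, so its volume is at least $c|E|$. As an affine image of a regular simplex, it contains an ellipsoid of comparable volume centred at its barycentre. The semiaxes of this ellipsoid are at most $\delta$, and their product is at least $c(\kappa^{7/2}\delta)^N$. Therefore at most $N/2$ of them are shorter than $2\rho=2\kappa^8\delta$. Let $W$ be the span of the other axes, and let $\pi$ be the orthogonal projection onto $W^\perp$. Its rank is at most $N/2$.

Choose $\xi_i=(a_i,d_i)\in\mathcal S$, let $\Sigma$ be their convex hull, and put $P=D^2\bar\psi(y_0)$. By \eqref{third} and \eqref{G} there is a vector $a_*$ such that
\begin{equation}\label{plane}
|a+Pd-a_*|\le C(\tau/\ell+\kappa^{-44}\delta^2)\le C\kappa^{80}
\end{equation}
on $\mathcal S$, and hence on $\Sigma$. By Taylor's formula there is an affine function $A$ with
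$$G_\xi(y_0)+\tfrac12a\cdot d=A(\xi)+\tfrac12d\cdot(a+Pd-a_*)+O(\kappa^{-44}\delta^3)=A(\xi)+O(\kappa^{142})\quad\text{on }\Sigma.$$
Thus $\tilde H\ge A-C\kappa^{142}$ on $\Sigma$. By \eqref{G}, $\tilde H\le A+C\kappa^{142}$ at the vertices. Now \eqref{cvx} yields
\begin{equation}\label{affine}
|\tilde H-A|\le C\kappa^{142}\quad\text{on }\Sigma.
\end{equation}

6) \emph{Conclusion.} Let $\xi=(a,d)$ be the barycentre of $\Sigma$, and let $y$, $p_*$, $\psi_*$ belong to it as in step 3. For $e\in W\cap B_{2\rho}$ there is a point $\xi'=\xi+(a',e)\in\Sigma$, where $a'$ depends linearly on $e$. By \eqref{plane}, $|a'+Pe|\le C\kappa^{80}$. For $z\in B_\rho$ the definitions and \eqref{affine} give
\begin{align*}
\psi_*(z+e)-\phi(y+z)&\le g_{\xi'}(y+z)-H(\xi)-a'\cdot(y+z)-p_*\cdot e\\
&\le H(\xi')-H(\xi)-a'\cdot(y+z)-p_*\cdot e\\
&\le w\cdot e-a'\cdot z-\tfrac12a'\cdot e+C\kappa^{142},
\end{align*}
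where $w\cdot e$ collects the terms that are linear in $e$ and independent of $z$. Replace $a'$ by $-Pe$ and put $Q(z)=\frac12Pz\cdot z+w\cdot z$. Since $C\kappa^{142}\le\kappa\rho^2$, we obtain
$$\psi_*(z')-Q(z')\le\phi(y+z)-Q(z)+\kappa\rho^2\qquad\text{for }z,z'\in B_\rho,\ \pi z=\pi z'.$$
Let
$$\theta_0(z')=Q(z')+\min\{\phi(y+z)-Q(z):z\in B_\rho,\ \pi z=\pi z'\}.$$
Then $\psi_*-\kappa\rho^2\le\theta_0\le\phi(y+\cdot)$ on $B_\rho$. The function $\theta=\max\{\theta_0,\psi_*\}$ satisfies $0\le\theta-\theta_0\le\kappa\rho^2$, so it is flat. It lies between the two sides of \eqref{star}, which contradicts step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{QI}]
We use induction on $N$, the case $N=0$ being trivial. Constants depend only on $N$.

1) \emph{Reduction to Lemma \ref{half}.} Subtracting one affine function from both $u$ and $v$, we may assume $u(0)=0$ and $u\ge-\frac12|x|^2$. Then $v\ge-1$, $v(x)\le2v(0)-v(-x)+|x|^2\le2$, and $u\le3$. By semiconvexity and semiconcavity, $u$ and $v$ are $C$-Lipschitz in $B_{3/4}$. So the bounds on $|p-q|$ and $|X|$ will follow from \eqref{touch}, if $\kappa_N$ is small.

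Replace $u$ by $u-80\kappa|x|^2-m$, where $m=\max(u-80\kappa|x|^2-v)\ge0$. It suffices to prove the theorem for this new $u$, which is $2$-semiconvex. Now $u\le v$ with equality at some point, and $v-u\ge4\kappa$ outside $B_{1/4}$. Take a smooth cutoff $0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and supported in the interior of $B_{3/4}$. Lemma \ref{half} applies to $\chi u-(1-\chi)$ and $\chi v+(1-\chi)$, for which $\Omega\subset B_{1/4}$. Hence \eqref{sep} holds for $u$ and $v$ at some points $x_0,y_0\in B_{1/4}$ where $v-u<4\kappa$.

2) \emph{Eliminating half of the variables.} Let $W=\ker\pi$. Replacing $Q$ by $Q-Q\circ\pi$ does not change \eqref{sep}. So we may assume that $Q(0)=0$ and that $Q$ is affine on every translate of $W^\perp$. On $B_1$ put
\begin{align*}
\hat u(z)&=\rho^{-2}\big(u(x_0+\rho z)-u(x_0)-\rho\,p\cdot z-Q(\rho z)\big),\\
\hat v(z)&=\rho^{-2}\big(v(y_0+\rho z)-v(y_0)-Q(\rho z)\big),
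\end{align*}
and for $z\in W^\perp\cap B_{1/2}$ put
$$U(z)=\max_{w\in W\cap B_{1/2}}\{\hat u(z+w)-200\kappa|w|^2\},\qquad V(z)=\min_{w\in W\cap B_{1/2}}\{\hat v(z+w)+200\kappa|w|^2\}.$$
Then $U$ is $2$-semiconvex, $V$ is $2$-semiconcave, and $U(0)\ge0\ge V(0)$. If $w$ is optimal for $U(z)$ or for $V(z)$, then \eqref{sep} gives
\begin{equation}\label{opt}
200\kappa|w|^2\le V(z)-U(z)+2\kappa.
\end{equation}
In particular $U\le V+2\kappa$.

3) \emph{Induction.} The dimension $k$ of $W^\perp$ is at most $N/2$, so $n_k\le n_N-1$. Apply the theorem in $W^\perp$ to $2U(\cdot/2)$ and $2V(\cdot/2)$, with $4\kappa$ in place of $\kappa$. We get points $\bar x,\bar y\in B_{1/4}$ where $V-U\le10\kappa$. We also get quadratic polynomials touching $U$ from above at $\bar x$ and $V$ from below at $\bar y$, on balls of radius $\frac12\kappa^{71(n_N-1)}$, whose Hessians differ by $O(\kappa)$.

By \eqref{opt}, optimizers $w_1$ for $U(\bar x)$ and $w_2$ for $V(\bar y)$ lie in $B_{1/4}$. For $z\in W^\perp\cap B_{1/2}$ and $w\in W\cap B_{1/2}$ we have
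$$\hat u(z+w)\le U(z)+200\kappa|w|^2,\qquad\hat v(z+w)\ge V(z)-200\kappa|w|^2,$$
with equality at $\bar x+w_1$ and at $\bar y+w_2$, respectively. Insert the two polynomials, undo the scaling and add back $Q$. This gives \eqref{touch} at $x=x_0+\rho(\bar x+w_1)$ and $y=y_0+\rho(\bar y+w_2)$, on balls of radius $\frac14\rho\,\kappa^{71(n_N-1)}\ge\kappa^{71n_N}$. At these points $v-u\le4\kappa+C\rho\le5\kappa$.
\end{proof}

\section{Monotone approximation schemes -- the error bound}\label{Sec:Main}

Our assumptions on the equation are those of \cite{J2}, with two control parameters instead of one. The constants are independent of $\alp$ and $\beta$.

\medskip
\noindent{\bf (A1)} $a^\ab=\frac12\sigma^\ab(\sigma^\ab)^T$ with $N\times P$ matrices $\sigma^\ab$, and $|\sigma^\ab|_1+|b^\ab|_1\le C$.

\medskip
\noindent{\bf (A2)} $|f^\ab(\cdot,0)|_0\le C$, $[f^\ab(\cdot,r)]_1\le C(1+|r|)$, and for some $\lambda>0$,
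$$\lambda(r-s)\le f^\ab(x,r)-f^\ab(x,s)\le C(r-s)\quad\text{whenever }r\ge s.$$

Under these assumptions \eqref{E} satisfies the comparison principle and has a unique bounded viscosity solution $u$. It belongs to $C^{0,\mu}(\R^N)$ for some $\mu\in(0,1]$. One can take $\mu=1$ if $\lambda$ is large compared with $[\sigma]_1$ and $[b]_1$, and in particular if $\sigma$ and $b$ do not depend on $x$; see \cite{Is,JK,J2}. Of the scheme we require the following.

\medskip
\noindent{\bf (S1)} (Monotonicity) $S(h,x,r,[\phi]_x)\ge S(h,x,r,[\psi]_x)$ for bounded functions $\phi\le\psi$.

\medskip
\noindent{\bf (S2)} (Stability) The solutions $u_h$ of \eqref{S} are continuous, and $\sup_h|u_h|_0<\infty$.

\medskip
\noindent{\bf (S3)} (Consistency) There are $K_i\ge0$ and $k_i>0$, $1\le i\le i_0$, such that for all smooth $\phi$ that are bounded together with their derivatives,
$$\big|F(x,\phi(x),D\phi(x),D^2\phi(x))-S(h,x,\phi(x),[\phi]_x)\big|\le\sum_{i=1}^{i_0}K_i|D^i\phi|_0\,h^{k_i}.$$

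Let $\gamma=\min\{k_i/i:K_i>0\}$, the exponent which appears in the convex theory \cite{BJ1,J2}. Our main result is the following.

\begin{theorem}\label{main}
Assume (A1), (A2) and (S1) -- (S3), and let $u\in C^{0,\mu}(\R^N)$ be the viscosity solution of \eqref{E}. Then for all sufficiently small $h$,
$$|u-u_h|_0\le Ch^{\theta},\qquad\theta=\frac{\mu}{2-\mu}\cdot\frac{\gamma}{150\,\lceil\log_2(N+1)\rceil}.$$
The constant $C$ depends only on $N$, $\mu$, $|u|_\mu$ and the constants in the assumptions.
\end{theorem}

\begin{remark}
The obstacle problem of \cite{J2} is the case where $\A$ has two elements and one of them carries the operator $r-g(x)$. Besides this structure, Theorem 4.2 of \cite{J2} requires a large $\lambda$, convexity of the discrete Bellman operator, and Lipschitz and continuous dependence estimates for the scheme. None of these is needed here. Where that theorem applies, its exponent $\gamma/3$ is larger than $\theta$. Theorem \ref{lower} shows that no such exponent is possible in general.
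\end{remark}

\begin{proof}
We bound $u-u_h$ from above. The other bound follows by passing to $-u$ and $-u_h$, since the order of $\inf$ and $\sup$ in \eqref{defF} plays no role below. Put
$$\eps=h^{\gamma/(150n_N)},\qquad\rho=\eps^{142n_N+2},$$
so that $h^\gamma\le\eps^2\rho$.

1) \emph{Regularization.} Let
$$U(x)=\max_{x'}\Big\{u(x')-\frac{|x-x'|^2}{2\eps}\Big\},\qquad V(y)=\min_{y'}\Big\{u_h(y')+\frac{|y-y'|^2}{2\eps}\Big\}.$$
These functions are $\eps^{-1}$-semiconvex and $\eps^{-1}$-semiconcave, respectively, and $C\eps^{-1/2}$-Lipschitz. Choose $x_0$ with $m:=(U-V)(x_0)\ge\sup(U-V)-\eps^5$. Apply Theorem \ref{QI} with $\kappa=\eps^2$ to $\eps^{-3}U(x_0+\eps^2\,\cdot)$ and $\eps^{-3}(V(x_0+\eps^2\,\cdot)+m)$. After scaling back we have $x,y\in B_{\eps^2}(x_0)$ and $p,q,X$ with $|p-q|\le C\eps$ and $|X|\le2/\eps$, such that for $|z|\le\rho$,
\begin{align*}
U(x+z)&\le U(x)+p\cdot z+\tfrac12Xz\cdot z+C\eps|z|^2,\\
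V(y+z)&\ge V(y)+q\cdot z+\tfrac12Xz\cdot z-C\eps|z|^2.
\end{align*}
Let $x'$ and $y'$ be optimal for $U(x)$ and $V(y)$. Then $\eps p=x'-x$ and $\eps q=y-y'$. Since $|x-x'|^2\le2\eps[u]_\mu|x-x'|^\mu$, we get
\begin{equation}\label{dist}
\eps|p|+|x'-y'|\le C\eps^{1/(2-\mu)}.
\end{equation}
Moreover,
\begin{equation}\label{val}
\sup(u-u_h)\le U(x)-V(y)+C\eps\le u(x')-u_h(y')+C\eps.
\end{equation}

2) \emph{Test functions for $u$ and $u_h$.} For $|\zeta|\le\rho/2$ take $z=\zeta-\frac\eps4X\zeta$ in the inequality $u(x'+\zeta)\le U(x+z)+|x'+\zeta-x-z|^2/(2\eps)$. Since
$$Xz\cdot z+\tfrac1\eps|\zeta-z|^2\le X\zeta\cdot\zeta-\big(\tfrac12-\tfrac18-\tfrac1{16}\big)\eps|X\zeta|^2,$$
we obtain the first of the inequalities
\begin{align*}
u(x'+\zeta)&\le u(x')+p\cdot\zeta+\tfrac12X'\zeta\cdot\zeta,&X'&=X-\tfrac\eps4X^2+C\eps I,\\
u_h(y'+\zeta)&\ge u_h(y')+q\cdot\zeta+\tfrac12Y'\zeta\cdot\zeta,&Y'&=X+\tfrac\eps4X^2-C\eps I.
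\end{align*}
The second follows in the same way with $z=\zeta+\frac\eps4X\zeta$. Since $X\xi\cdot\xi-X\eta\cdot\eta=(X\xi+X\eta)\cdot(\xi-\eta)$, Young's inequality gives
\begin{equation}\label{matrix}
X'\xi\cdot\xi-Y'\eta\cdot\eta\le\tfrac2\eps|\xi-\eta|^2+C\eps(|\xi|^2+|\eta|^2)\qquad\text{for }\xi,\eta\in\R^N.
\end{equation}

3) \emph{The scheme.} By the choice of $y'$, $u_h(y'+\zeta)\ge u_h(y')+q\cdot\zeta-|\zeta|^2/(2\eps)$ for all $\zeta$. Let $0\le\chi\le1$ be smooth, supported in $B_1$ and equal to $1$ near $0$. Put $\chi_\rho=\chi(2\,\cdot/\rho)$ and
$$\phi(y'+\zeta)=\chi\Big[u_h(y')+q\cdot\zeta+\tfrac12\chi_\rho Y'\zeta\cdot\zeta-(1-\chi_\rho)\frac{|\zeta|^2}{2\eps}\Big]-(1-\chi)|u_h|_0,$$
with the cutoffs evaluated at $\zeta$. Then $\phi\le u_h$ with equality at $y'$, and $|D^i\phi|_0\le C\eps^{-1}\rho^{-i}$ for $i\le i_0$. By (S1) and (S3),
$$0\le S(h,y',\phi(y'),[\phi]_{y'})\le F(y',u_h(y'),q,Y')+\frac C\eps\sum_{i=1}^{i_0}\Big(\frac{h^\gamma}\rho\Big)^i,$$
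and the last term is at most $C\eps$.

4) \emph{Conclusion.} Since $u$ is a subsolution, $F(x',u(x'),p,X')\le0$. We subtract the two inequalities, apply \eqref{matrix} to the columns of $\sigma^\ab(x')$ and $\sigma^\ab(y')$, and use (A1), (A2) and \eqref{dist}. This gives
$$\lambda\big(u(x')-u_h(y')\big)^+\le C\Big(\frac{|x'-y'|^2}\eps+(1+|p|)|x'-y'|+\eps\Big)\le C\eps^{\mu/(2-\mu)}.$$
The theorem now follows from \eqref{val}.
\end{proof}

\section{Applications}\label{Sec:App}

The schemes in this section have the form
\begin{equation}\label{Lh}
\inf_{\alp\in\A}\sup_{\beta\in\B}\big\{-L_h^\ab u_h(x)+f^\ab(x,u_h(x))\big\}=0,
\end{equation}
where $L_h^\ab\phi(x)$ is a finite sum of differences $\phi(x+\eta)-\phi(x)$ with nonnegative weights. So (S1) holds. For small $\vartheta>0$ the map $\phi\mapsto\phi-\vartheta S(h,\cdot,\phi,[\phi])$ is a monotone contraction of the bounded uniformly continuous functions. This gives a unique solution $u_h$ in this class, a comparison principle, and the bound $\lambda|u_h|_0\le\sup_\ab|f^\ab(\cdot,0)|_0$. Hence (S2) holds as well.

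\subsection{A finite difference scheme}

For $e\in\Z^N$ let $D_e\phi(x)=(\phi(x+he)-\phi(x))/h$ and $\Delta_e=(D_e+D_{-e})/h$. We assume diagonal dominance:

\medskip
\noindent{\bf (A3)} $a_{ii}^\ab(x)\ge\sum_{j\ne i}|a_{ij}^\ab(x)|$ for all $i$, $x$, $\alp$, $\beta$.

\medskip\noindent
Kushner's scheme \cite{KD} is \eqref{Lh} with (omitting $\alp,\beta$)
$$L_h=\sum_i\Big(a_{ii}-\sum_{j\ne i}|a_{ij}|\Big)\Delta_{e_i}+\sum_{i<j}\big(a_{ij}^+\Delta_{e_i+e_j}+a_{ij}^-\Delta_{e_i-e_j}\big)+\sum_i\big(b_i^-D_{e_i}+b_i^+D_{-e_i}\big).$$
By Taylor's formula the consistency error is at most $C(h|D^2\phi|_0+h^2|D^4\phi|_0)$, so $\gamma=1/2$. Theorem \ref{main} gives the following bound, in which $a$ may depend on $x$.

\begin{proposition}\label{FDMrate}
Assume (A1) -- (A3) and $u\in C^{0,1}(\R^N)$. Then Kushner's scheme satisfies $|u-u_h|_0\le Ch^{1/(300n_N)}$ for small $h$.
\end{proposition}

\subsection{Control schemes}

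Discretizing the underlying game in time, as in \cite{Me} for control problems, leads to \eqref{Lh} with
$$L_h\phi(x)=\frac1{2Ph}\sum_{m=1}^P\sum_\pm\Big(\phi\big(x-hb(x)\pm\sqrt{Ph}\,\sigma_m(x)\big)-\phi(x)\Big),$$
where $\sigma_m$ is the $m$-th column of $\sigma$. The consistency error is at most $Ch\sum_{i=2}^4|D^i\phi|_0$, so $\gamma=1/4$.

\begin{proposition}
Assume (A1), (A2) and $u\in C^{0,1}(\R^N)$. Then the control scheme satisfies $|u-u_h|_0\le Ch^{1/(600n_N)}$ for small $h$.
\end{proposition}

\subsection{The obstacle problem}

For Kushner's scheme applied to the obstacle problem, Proposition 5.1 of \cite{J2} gives the exponent $1/6$, or $1/4$ for a semiconvex obstacle. We note that this special non-convexity causes no loss at all. The argument is Krylov's regularization, which was used for one side of the estimate in \cite{BMZ}, applied to both the equation and the scheme as in \cite{K1}. Conditions ensuring the Lipschitz bounds assumed here are given in the appendices of \cite{J2}.

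\begin{proposition}
Let $u$ solve $\min\{F,u-g\}=0$ and $u_h$ solve $\min\{S,u_h-g\}=0$, where $\A$ is a singleton, (A1) -- (A3) hold, $a$ is independent of $x$, and $S$ is Kushner's scheme. If $|g|_1+|u|_1+\sup_h|u_h|_1<\infty$, then $|u-u_h|_0\le Ch^{1/2}$.
\end{proposition}

\begin{proof}
Let $w$ be the mollification of $u$ on the scale $\delta=h^{1/2}$. At each point $x$, either $w(x)-g(x)\le C\delta$, or $u>g$ in $B_{2\delta}(x)$. In the second case $u$ is a subsolution of $F=0$ in this ball. By the Lipschitz bounds it satisfies there, for every $\beta$, the constant coefficient inequality
$$-\tr[a^\beta D^2u]+b^\beta(x)\cdot Du+f^\beta(x,w(x))\le C\delta.$$
Such an inequality is preserved by mollification \cite{BJ1}. By consistency,
$$S(h,x,w(x),[w]_x)\le C(\delta+h\delta^{-1}+h^2\delta^{-3})\le C\delta.$$
So $w-C\delta$ is a subsolution of the obstacle scheme, and $u-u_h\le C\delta$. The same argument applied to $u_h$ gives a smooth subsolution of the obstacle problem within $C\delta$ of $u_h$. Hence $u_h-u\le C\delta$.
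\end{proof}

\section{The dependence on the dimension is optimal}\label{Sec:Low}

\begin{theorem}\label{lower}
There is an absolute constant $c$ with the following property. For every integer $n\ge1$ and every $N\ge7^n$ there is an equation \eqref{model}, with $|f^{\alp,j}|_1\le1$, for which the scheme \eqref{modelS} satisfies
$$|u-u_h|_0\ge h^{c/n}$$
along a sequence $h\to0$.
\end{theorem}

\begin{remark}
The constants in Theorems \ref{main} and \ref{lower} are far apart, so only the order of $\gamma_N$ is determined. The example is degenerate, and it does not exclude a dimension-free exponent for uniformly elliptic equations.
\end{remark}

Let $U,V$ be bounded functions on $\R^k$, with $V$ smooth. We call $(U,V)$ a \emph{pair of type} $(K;r_1,\dots,r_k)$ if $U$ is $Kr_j$-Lipschitz in $x_j$ for each $j$, and if the following holds. Whenever a smooth $\phi$ touches $U$ locally from above at $x$, and $x'$ satisfies $x_1'\in\Z$ and $|x_j-x_j'|\le r_j$ for all $j$, then
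\begin{equation}\label{pair}
\max_{1\le j\le k}\big\{\del_j^2\phi(x)-\del_j^2V(x')\big\}\ge1.
\end{equation}
We call $r_j$ the \emph{range} of $x_j$. For example, $U=-\cos2\pi x$ and $V=0$ form a pair of type $(K;\frac18)$ on $\R$ for every $K\ge16\pi$. The next lemma, proved in the Appendix, enlarges one range at the price of six new variables.

\begin{lemma}\label{step}
There are absolute constants $c_1,C_*\ge1$ such that the following holds for all large integers $R$ and all $K\ge R^{c_1}$. Let $(U,V)$ be a pair of type $(K;r_1,\dots,r_k)$ and let $1\le i\le k$. Then there is a pair $(U^*,V^*)$ of type $(C_*K;r_1^*,\dots,r_{k+6}^*)$, where $r_j^*\in[Rr_i/C_*,R^{32}r_i]$ if $j=i$ or $j>k$, and $r_j^*=r_j$ otherwise. Moreover,
\begin{gather*}
|U^*|_0+|V^*|_0\le C_*(|U|_0+|V|_0)+K^2r_i^2,\\
|D^2V^*|_0\le C_*|D^2V|_0+K,\qquad|D^4V^*|_0\le C_*|D^4V|_0+K^{-1/4}r_i^{-2}.
\end{gather*}
\end{lemma}

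\begin{proof}[Proof of Theorem \ref{lower}]
1) \emph{A pair with large ranges.} Let $R$ be large in terms of $n$, and put $r=\frac18(R/C_*)^n$. Start from the example above with $K=R^{c_1}$, and apply Lemma \ref{step} to a variable of range less than $r$ as long as there is one. Each application replaces a variable by seven variables whose ranges are at least $R/C_*$ times larger. So the process ends after fewer than $7^n$ applications, with at most $7^n$ variables. Adding dummy variables, we get a pair $(U,V)$ on $\R^N$ with all ranges at least $r$. With $M=R^{2c_1+1}$ and $R$ large enough, it satisfies
$$|U|_0+|V|_0\le Mr^2,\qquad|D^2V|_0\le M,\qquad|D^4V|_0\le1.$$

2) \emph{An equation for one value of $h$.} Put $\delta=1/(8M)$, $h=\delta^{1/2}/r$, and
$$\bar U(x)=\delta h^2\big(U(x/h)-Mr^2\big),\qquad\bar V(x)=\delta h^2\big(V(x/h)-5Mr^2\big).$$
Since $h^2Mr^2=\frac18$, we have $-\frac14\delta\le\bar U\le0$ and $-\frac34\delta\le\bar V\le-\frac12\delta$. For $\alp\in h\Z^N$ let
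$$f^{\alp,0}(x)=\delta\Big(1-\frac{|x-\alp|}{hr}\Big)^+,\qquad f^{\alp,j}(x)=f^{\alp,0}(x)+\del_j^2\bar V(\alp)\quad(1\le j\le N).$$
Then $|f^{\alp,j}|_1\le\delta+\delta M+\delta^{1/2}\le1$. Consider
\begin{equation}\label{supmin}
u+\sup_\alp\min_{0\le j\le N}\big\{-\del_j^2u+f^{\alp,j}(x)\big\}=0.
\end{equation}
This takes the form \eqref{model} when $u$ and $f$ are replaced by $-u$ and $-f$.

The function $\bar U$ is a subsolution of \eqref{supmin}. Indeed, let a test function touch $\bar U$ from above at $x$. For every $\alp$ the minimum in \eqref{supmin} is nonpositive: use $j=0$ if $|x-\alp|\ge hr$, and \eqref{pair} otherwise.

The function $\bar V$ is a supersolution of the scheme at every $x\in h\Z^N$. Indeed, $|\Delta_{e_j}\bar V-\del_j^2\bar V|\le\delta/12$, so for $\alp=x$ the minimum is at least $\frac{11}{12}\delta$.

3) \emph{One equation for a sequence of $h$.} Take $R_m\to\infty$ and give the objects of step 2 the index $m$. Choose balls $D_m=B_{1/\delta_m}(x_m)$ with $x_m\in h_m\Z^N$, at mutual distances at least $1$. In \eqref{supmin} let $\alp$ run through the union of the sets $D_m\cap h_m\Z^N$, and for $\alp\in D_m$ use the functions $f^{\alp,j}$ belonging to $R_m$. Then $|u|_0,|u_h|_0\le1$.

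In $D_m$ we have $f^{\alp,0}=0$ for all $\alp\notin D_m$. So $\bar U_m$ is still a subsolution in $D_m$, and $\bar V_m$ is still a supersolution of the scheme on $D_m\cap h_m\Z^N$. The function $\psi=2\delta_m^2(|x-x_m|^2+2)$ satisfies $\psi\ge\del_j^2\psi=\Delta_{e_j}\psi\ge0$, and $\psi\ge2$ outside the interior of $D_m$. By comparison, $u\ge\bar U_m-\psi$ in $D_m$, and $u_{h_m}\le\bar V_m+\psi$ on $D_m\cap h_m\Z^N$. For large $m$ this gives
$$u(x_m)-u_{h_m}(x_m)\ge\tfrac14\delta_m-8\delta_m^2\ge R_m^{-2c_1-2}.$$
Since $h_m\le R_m^{-n/2}$ for large $m$, the theorem holds with $c=4c_1+4$.
\end{proof}

\appendix
\section{The proof of Lemma \ref{step}}

We work on the seven-dimensional torus $\T$ with coordinates
$$\zeta=(w,t,s,y_1,y_2),\qquad w=(w_1,w_2,w_3).$$
The period $p_j$ of $\zeta_j$ is $2R$ for each $w_i$, $R$ for $t$, and $1$ for $s,y_1,y_2$. Put $R_j=R$ for the coordinates $w_i$ and $t$, $R_j=R^2$ for $s$, and $R_j=R^{32}$ for $y_1,y_2$. Let $\mathcal Q=\{b\in\R^7:|b_j|\le R_j\}$. A quantity is \emph{tame} if its absolute value is at most $R^c$ for an absolute constant $c$.

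The new function $U^*$ will be a maximum of translates of $U$. It is described by a set $\LL\subset\T\times\R\times\R$ of \emph{labels} $(\zeta,\sigma,z)$, where $\sigma$ is a shift and $z$ is a height. A label is \emph{dominated} if there is $(\zeta,\sigma',z')\in\LL$ with $z'>z+|\sigma-\sigma'|$. A label has \emph{curvature $\varkappa$ in direction $j$} if $(\zeta+\tau e_j,\sigma,z(\tau))\in\LL$ for all small $|\tau|$, for some smooth $z(\cdot)$ with $z(0)=z$ and $z''(0)=\varkappa$.

\begin{lemma}\label{labels}
There is an absolute constant $C_1$ such that for all large $R$ there are a smooth function $E$ on $\T$ and a compact set $\LL$ of labels with the following properties.

(i) $|\del_jE|_0\le C_1R_j$. The function $E$, its derivatives up to order four, and the entries $\sigma,z$ of all labels are tame. Every $\zeta\in\T$ occurs in some label.

(ii) If $(\zeta,\sigma,z)\in\LL$ is not dominated and $b\in\mathcal Q$, then one of the following holds:
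\begin{itemize}
\item[(a)] the label has curvature at least $2-\del_j^2(b\cdot DE)(\zeta)$ in some direction $j\ne1$;
\item[(b)] $|b_1-\sigma|\le C_1$, and the label has curvature at least $-C_1-\del_1^2(b\cdot DE)(\zeta)$ in direction $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A$ be a large absolute constant, fixed in step 4. The constants $C$ do not depend on $A$ or $R$.

1) \emph{The function $E$.} Consider all $\alp=(c,\upsilon,P)\in R^{-3}\Z^7$ with $c\in[0,2R)^3$, $\upsilon\in\R$, $|\upsilon|\le2AR^2$, and $P\in\R^3$, $|P|\le2AR$. For large $R$ there are at most $R^{30}$ of them. Let $E_\alp(w)$ be a smooth $2R$-periodic function with
$$E_\alp(c+\xi)=\upsilon+P\cdot\xi+\xi_1(\xi_2^2-\xi_3^2)\quad\text{for }|\xi|\le2,$$
obtained by cutting off the affine part on the scale $R$ and the cubic part on the scale $1$. Then $|E_\alp|_0\le CAR^2$ and $|D^iE_\alp|_0\le CAR$ for $1\le i\le4$.

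Choose distinct points $y^\alp\in R^{-30}\Z\cap[0,1)$. Choose smooth $1$-periodic functions $\chi_\alp$ with disjoint supports, equal to $1$ near $y^\alp$, with $|\chi_\alp^{(i)}|\le CR^{30i}$ for $0\le i\le4$. Let $\chi$ be a fixed smooth $1$-periodic function, equal to $1$ near $0$ and to $0$ near $\frac12$. Put $\hat E(w,y)=\sum_\alp\chi_\alp(y)E_\alp(w)$ and
$$E(\zeta)=\chi(t/R)\big[\chi(s)\hat E(w,y_1)+(1-\chi(s))\hat E(w,y_2)\big].$$
Thus $y_1$ and $y_2$ each store an index $\alp$, the variable $s$ selects one of the two, and $t$ can switch $E$ off. The bounds on $E$ in (i) are immediate.

2) \emph{The labels.} The \emph{basic labels} of $\alp=(c,\upsilon,P)$ are
$$\big((w,0,0,y^\alp,y_2),\ P_1,\ z_\alp(w)\big),\qquad|w-c|\le1,\quad y_2\text{ arbitrary},$$
where
$$z_\alp(w)=-\tfrac12|DE_\alp(w)|^2-R^{-2}E_\alp(w)^2-20|w-c|^2.$$
Let $\zeta_j$ be one of $t,s,y_1,y_2$. Let $\omega_j(\zeta)$ be $1$ plus the maximum of $|\del_j^2(b\cdot DE)|$ over $b\in\mathcal Q$ and over the circle $\zeta+\R e_j$. A \emph{move} in this coordinate turns $(\zeta,\sigma,z)$ into
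$$\big(\zeta+\tau e_j,\ \sigma,\ z-1-\omega_j(\zeta)\tau(p_j-\tau)\big),\qquad0\le\tau\le p_j.$$
Its \emph{cost}, the loss in height, is at most $1+\omega_jp_j^2/4$, which is tame. Let $\LL$ consist of all labels obtained from basic labels by at most four moves. It is compact, and all its entries $\sigma,z$ are tame.

3) \emph{Every point has a label.} Given $\zeta=(w,t,s,y_1,y_2)$, choose $\beta=(c,0,0)$ with $|w-c|\le R^{-3}$. Start from the basic label of $\beta$ at $(w,0,0,y^\beta,y_2)$, whose height is at least $-1$. Move $t$ to $R/2$. Then move $s$, $y_1$ and finally $t$ to their values in $\zeta$. This gives a label at $\zeta$ with $\sigma=0$, and proves (i).

The two middle moves cost at most $2$ each, since $E=0$ near $t=R/2$. Near a $t$-circle on which $s=0$ and $y_1=y^\alp$ we have $E=\chi(t/R)E_\alp(w)$, and so
$$\omega_j\le1+C(R^{-1}|DE_\alp|_0+R^{-2}|E_\alp|_0)\le CA.$$
Hence, if $\zeta$ carries a basic label, then it also carries a label $(\zeta,0,z')$ with $z'\ge-CAR^2$.

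4) \emph{Basic labels with $|w-c|=1$ are dominated.} Let $(\zeta,\sigma,z)$ be such a label of $\alp$. Suppose first that $|DE_\alp(w)|\ge AR$ or $|E_\alp(w)|\ge AR^2$. Then $z\le-\frac12A^2R^2$, while $|\sigma|\le2AR$. So the label of step 3 dominates, once $A$ is fixed large enough.

Otherwise there is an index $\beta=(c',\upsilon',P')$ with
$$|w-c'|+|E_\beta(w)-E_\alp(w)|+|DE_\beta(w)-DE_\alp(w)|\le CR^{-3}.$$
Then $z_\beta(w)\ge z+19$ and $|P_1'-\sigma|\le2$. Start from the basic label of $\beta$ at $(w,0,0,y^\beta,y^\beta)$. Move $s$ to $\frac12$, then $y_1$ to $y^\alp$, then $s$ to $0$, and finally $y_2$ to its value in $\zeta$. In the first, second and fourth move, $E$ is independent of the moving coordinate near the circle, so $\omega_j=1$. In the third move $E=E_\beta+\chi(s)(E_\alp-E_\beta)$ near the circle, so $\omega_j\le1+C(R+R^2)R^{-3}\le2$. The total cost is at most $8$. We arrive at a label $(\zeta,P_1',z')$ with $z'\ge z+11$, and it dominates.

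5) \emph{Proof of (ii).} Suppose that the label is the result of a move in direction $j$. Then $0<\tau<p_j$, since otherwise the preceding label dominates it. So it has curvature $2\omega_j$ in direction $j$, and (a) holds.

Otherwise it is a basic label of some $\alp$, and $|w-c|<1$ by step 4. It has curvature $\del_j^2z_\alp(w)$ in the directions $j=1,2,3$. Near $\zeta$ we have $E=E_\alp(w)$, and differentiation gives
$$\del_j^2(z_\alp+b\cdot DE)=\begin{cases}O(1),&j=1,\\ 2(b_1-\sigma)+O(1),&j=2,\\ -2(b_1-\sigma)+O(1),&j=3,\end{cases}$$
with bounds depending only on $A$. If $C_1$ is large, then (a) holds when $|b_1-\sigma|>C_1$, and (b) holds otherwise.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Let $l=r_iK^{1/2}$, and replace $U$ and $V$ by $l^{-2}U(l\,\cdot)$ and $l^{-2}V(l\,\cdot)$. This preserves $K$ and \eqref{pair}, divides the ranges by $l$, and changes the condition on $x'$ to $lx_1'\in\Z$. Now $r_i=K^{-1/2}$. Put $C_2=C_1+2$ and $\Lambda=C_2K^{1/2}$. Then $r_i=C_2/\Lambda$, and $C_2U$ is $\Lambda$-Lipschitz in $x_i$.

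We regard functions on $\T$ as periodic functions on $\R^7$, identify $w_1$ with $x_i$, and write $\hat x$ for the other old variables. Define
\begin{align*}
U^*(\hat x,\zeta)&=\Lambda E(\zeta)+\max_{(\zeta^*,\sigma,z)\in\LL}\big\{z-\Lambda\,\mathrm{dist}_\T(\zeta,\zeta^*)+C_2U(\hat x,w_1-\sigma/\Lambda)\big\},\\
V^*(\hat x,\zeta)&=\Lambda E(\zeta)+C_2V(\hat x,w_1),
\end{align*}
and give $\zeta_j$ the range $R_j/\Lambda=R_jr_i/C_2$. The Lipschitz constant of $U^*$ in $\zeta_j$ is at most $\Lambda(C_1R_j+2)\le C_2^3K\cdot R_j/\Lambda$. So the ranges and the Lipschitz constants are as claimed, with $C_*=C_2^3$. When the scaling is undone, the new terms in the three estimates of the lemma are tame multiples of $\Lambda l^2$, $\Lambda$ and $\Lambda l^{-2}$, respectively. These estimates therefore hold if $c_1$ is large.

It remains to check \eqref{pair}. Let $\phi$ touch $U^*$ from above at $(\hat x,\zeta)$, and let $(\hat x',\zeta')$ be a point as in the definition of a pair. Then $b=\Lambda(\zeta-\zeta')\in\mathcal Q$. Let $(\zeta^*,\sigma,z)$ be a maximizing label. It is not dominated, because $C_2U$ is $\Lambda$-Lipschitz in $x_i$. Comparison with a label at $\zeta$ shows that $\Lambda\,\mathrm{dist}_\T(\zeta,\zeta^*)$ is tame. By Taylor's formula, for every $j$,
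\begin{equation}\label{lin}
\big|\Lambda\del_j^2E(\zeta)-\Lambda\del_j^2E(\zeta')-\del_j^2(b\cdot DE)(\zeta^*)\big|\le1,
\end{equation}
since the left-hand side is a tame multiple of $1/\Lambda$ and $c_1$ is large. We now apply Lemma \ref{labels} (ii), and write $\varkappa$ for the curvature it provides.

In case (a), translate $\zeta$ and $\zeta^*$ together in direction $j\ne1$. The distance and the term containing $U$ do not change, so $\del_j^2\phi(\hat x,\zeta)\ge\Lambda\del_j^2E(\zeta)+\varkappa$. Also $\del_j^2V^*(\hat x',\zeta')=\Lambda\del_j^2E(\zeta')$. By \eqref{lin} the difference is at least $1$.

In case (b), translate $\zeta$ and $\zeta^*$ together in direction $1$, and let $\hat x$ vary. This produces a smooth function touching $C_2U$ from above at $(\hat x,w_1-\sigma/\Lambda)$. Its pure second derivatives in the variables $\hat x$ are those of $\phi$, and the one in $x_i$ is $\del_{w_1}^2\phi-\Lambda\del_1^2E(\zeta)-\varkappa$. Since
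$$|w_1-\sigma/\Lambda-w_1'|=|b_1-\sigma|/\Lambda\le r_i,$$
we may use \eqref{pair} for the old pair, with the point $(\hat x',w_1')$. So one of these second derivatives exceeds the corresponding derivative of $C_2V$ at $(\hat x',w_1')$ by at least $C_2$. If it belongs to one of the variables $\hat x$, then \eqref{pair} holds for the new pair. If it belongs to $x_i$, then \eqref{lin} and (b) give
$$\del_{w_1}^2\phi(\hat x,\zeta)-\del_{w_1}^2V^*(\hat x',\zeta')\ge C_2+\varkappa+\del_1^2(b\cdot DE)(\zeta^*)-1\ge C_2-C_1-1=1.$$
This completes the proof.
\end{proof}

\end{document}
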